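\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[english]{babel}
\usepackage{hyperref}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\homeo}{\mathrm{Homeo}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\inte}{\operatorname{int}}

\newtheorem{ques}{Question}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{coro}[lemm]{Corollary}

\title{On maximal closed groups of homeomorphisms of a manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
Let $M$ be a connected manifold of dimension at least two, which need not be compact or triangulable. We prove that the elements of $\homeo_0(M)$ preserving volume up to a constant factor form a maximal closed subgroup. We also prove that the M\"obius group of a sphere of dimension at least two is \emph{not} maximal: it lies in infinitely many pairwise non-conjugate closed groups. This answers two questions of Le Roux and disproves a conjecture of Kwakkel and Tal.
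\end{abstract}

\section{Introduction}

Which closed subgroups of $\homeo_0(M)$, the group of homeomorphisms of a manifold $M$ that are isotopic to the identity, are maximal? Two kinds of candidates come to mind: stabilizers of measures, and large Lie groups. On the circle, the stabilizer $SO(2)$ of Lebesgue measure is not maximal, whereas the M\"obius group $PSL(2,\bbR)$ is maximal by a theorem of Giblin and Markovic (\cite{GiMa06}). We will show that in every higher dimension the two roles are exchanged.

Here is what was known. Le Roux proved that the measure-preserving elements form a maximal closed subgroup when $M$ is compact, triangulable and of dimension at least two (\cite{LeRoux}; for the two-sphere see also \cite{KwTa13,Kwakkel15}). Guided by Ghys's list of closed transitive groups on the circle (\cite{Ghys01}), he asked whether his theorem is part of a classification.

\begin{ques}\label{q.list}
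Apart from Lie groups, are the area-preserving group and the centralizer of the antipodal map the only proper closed transitive subgroups of $\homeo_0(\bbS^2)$, up to conjugacy?
\end{ques}

\begin{ques}\label{q.mobius}
Must a closed subgroup of $\homeo_0(\bbS^2)$ that strictly contains $PSL(2,\bbC)$ be the whole group?
\end{ques}

The intersection of the two groups of Question~\ref{q.list} has to be added to the list. It appears in the finite diagram of closed groups containing $SO(3)$ drawn by Kwakkel and Tal (\cite{KwTa13}), who asked whether their diagram is exhaustive. Their \emph{kernel subgroup conjecture} has three parts: Question~\ref{q.mobius} has a positive answer; $SL(3,\bbR)$ is maximal in the centralizer of the antipodal map; and a closed group containing $SL(3,\bbR)$ either lies in this centralizer or is the whole group. In the direction of the first part, Lakatos and Tal showed that a group of orientation-preserving diffeomorphisms strictly containing $PSL(2,\bbC)$ is $4$-transitive and has an element of positive entropy (\cite{LaTa23}).

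We begin by removing the hypotheses on $M$ from Le Roux's theorem. Let $M$ be any connected, second countable topological manifold without boundary, of dimension $n\geq2$. The group $\homeo(M)$ carries the compact-open topology. A Borel measure $\mu$ is \emph{good} if it is finite on compact sets, has no atom and has full support. A homeomorphism $f$ \emph{rescales} $\mu$ if $f_*\mu$ is a constant multiple of $\mu$. We denote by $H_\mu$ the group generated by the $\mu$-preserving homeomorphisms that have compact support in some open set homeomorphic to $\bbR^n$. By Alexander's trick, $H_\mu\subset\homeo_0(M)$.

\begin{theo}\label{theo.measure}
Let $\mu$ be a good measure on $M$, and let $G$ be a closed subgroup of $\homeo(M)$ containing $H_\mu$. Then either every element of $G$ rescales $\mu$, or $G$ contains $\homeo_0(M)$. In particular, the elements of $\homeo_0(M)$ that rescale $\mu$ form a maximal closed subgroup of $\homeo_0(M)$.
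\end{theo}

When $\mu$ is finite, rescaling $\mu$ means preserving it. The homotheties of $\bbR^n$ show that the distinction is needed in general.

Our main result is that the expected classification fails. Let $n\geq2$, and let $(M,L)$ be one of the following \emph{classical pairs}:
\begin{itemize}
\item $M=\bbS^n$, and $L$ is the group of orientation-preserving M\"obius maps;
\item $M=\bbS^n$, seen as the space of rays of $\bbR^{n+1}$, and $L=SL(n+1,\bbR)$;
\item $M=\RP^n$ and $L=PSL(n+1,\bbR)$.
\end{itemize}

\begin{theo}\label{theo.exotic}
Let $(M,L)$ be a classical pair, and let $\mathcal U_1,\dots,\mathcal U_m$ be non-empty open subsets of $\homeo_0(M)$. There exists a proper closed connected subgroup of $\homeo_0(M)$ that contains $L$ and meets every $\mathcal U_i$. Moreover, $L$ is contained in infinitely many closed connected subgroups of $\homeo_0(M)$ that are pairwise non-conjugate in $\homeo(M)$.
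\end{theo}

Thus Question~\ref{q.mobius} has a negative answer, and no finite list describes the closed transitive groups of the two-sphere up to conjugacy. For $n=2$ the three classical pairs refute the three parts of the kernel subgroup conjecture; for the second part, one lifts the groups from $\RP^2$ to $\bbS^2$. The last theorem shows that a counterexample to Question~\ref{q.mobius} has to be very irregular.

\begin{theo}\label{theo.regular}
Let $g\in\homeo_0(\bbS^2)$ have, at some point, an invertible derivative that is not conformal. Then $g$ and $PSL(2,\bbC)$ generate a dense subgroup of $\homeo_0(\bbS^2)$. This applies to every quasiconformal $g\notin PSL(2,\bbC)$.
\end{theo}

We will deduce that the intermediate groups are not Lie groups, so that they are also counterexamples to Question~\ref{q.list}. We do not classify these groups, and we do not know whether $PSL(2,\bbC)$ is contained in some maximal closed subgroup.

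Sections~\ref{s.local} and~\ref{s.measure} prove Theorem~\ref{theo.measure}. They follow Le Roux's idea of transferring mass between adjacent cells, but the transfers all take place in one chart. Sections~\ref{s.thick} and~\ref{s.exotic} prove Theorem~\ref{theo.exotic}. There we construct a homeomorphism $f$ such that the elements of the group $\langle L,fLf^{-1}\rangle$ cannot have arbitrarily complicated trapping regions, a property that passes to the closure. Section~\ref{s.regular} proves Theorem~\ref{theo.regular}.

\section{Localization}\label{s.local}

In this section and the next one, $G$ is a closed subgroup of $\homeo(M)$ containing $H_\mu$ and some element $f$ that does not rescale $\mu$. We look for elements of $G$ that push a prescribed small mass through a given wall. Throughout the paper, $D(x,r)$ is the open ball of center $x$ and radius $r$.

\paragraph{Oxtoby--Ulam theorem}
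We only use this theorem on a cube (\cite{OxUl41}): \emph{if two good measures on $[0,1]^n$ vanish on the boundary and have the same total mass, then one is the image of the other under a homeomorphism fixing the boundary pointwise.} Every point of $M$ is interior to a cube with $\mu$-null boundary. It is therefore the center of a \emph{Lebesgue chart}, that is, an open neighborhood identified with a euclidean ball centered at $0$ in such a way that $\mu$ becomes Lebesgue measure.

\paragraph{Fragmentation}
The isotopy extension and fragmentation theorems of Edwards and Kirby (\cite{EdKi71}) give the following statement. \emph{Given an open cover of $M$, every element of $\homeo_0(M)$ coincides, on any prescribed compact set, with a finite product of homeomorphisms each having compact support in a member of the cover.}

\paragraph{Local motions}
\emph{An orientation-preserving isometry $T$ of $\bbR^n$ with $|T(0)|\leq r$ coincides on $D(0,r)$ with a volume-preserving homeomorphism supported in $D(0,4r)$.} Indeed, since $n\geq2$, a translation is a product of two half-turns. Hence $T=R_2R_1$, where $R_1$ is a rotation fixing $0$ and $R_2$ is a rotation fixing $T(0)/2$. A rotation fixing $c$ coincides on $D(c,2r)$ with a twist $x\mapsto c+R_{|x-c|}(x-c)$ supported in $D(c,3r)$, where $(R_t)$ is a path in $SO(n)$, and twists preserve volume.

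Using this in Lebesgue charts, we see that the orbits of $H_\mu$ are open. Thus $H_\mu$ is transitive on $M$.

\begin{lemm}\label{l.support}
Every non-empty open set $U\subset M$ contains the support of an element of $G$ that does not preserve $\mu$.
\end{lemm}

\begin{proof}
Let $\nu=f_*\mu$, so that $G$ contains $fH_\mu f^{-1}=H_\nu$. As $M$ is connected, there is a point $x$ such that $\mu$ and $\nu$ are proportional on no neighborhood of $x$. After conjugating by an element of $H_\mu$, it is enough to treat the case $x\in U$.

Suppose that all the elements of $H_\nu$ supported in $U$ preserve $\mu$, and work in a Lebesgue chart for $\nu$ centered at $x$. For small $r$, local motions give $\mu(E+v)=\mu(E)$ for every Borel set $E\subset D(0,r)$ and every $|v|\leq r$. Hence the half-open dyadic cubes of a given size contained in $D(0,r/2)$ all have the same $\mu$-measure. So $\mu$ is proportional to $\nu$ on this ball, a contradiction.
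\end{proof}

Let $W\subset M$ be the image of an embedding of $[-1,1]^n$. We denote by $W^+$, $W^-$ and $\Sigma$ the images of $\{x_1\geq0\}$, $\{x_1\leq0\}$ and $\{x_1=0\}$.

\begin{lemm}\label{l.transfer}
Assume that $\mu(\partial W^+)=\mu(\partial W^-)=0$. For every real number $t$ close enough to $0$, there exists $g\in G$, supported in the interior of $W$, such that
$$
\mu(g(\Sigma))=0\quad\text{and}\quad\mu(g(W^+))=\mu(W^+)+t.
$$
\end{lemm}

\begin{proof}
Applying the Oxtoby--Ulam theorem to each half, we identify $W$ with a box of $\bbR^n$ having $0$ in its interior, so that $\mu$ is Lebesgue measure and $W^+=W\cap\{x_1\geq0\}$. Choose $r$ with $D(0,4r)\subset W$. Lemma~\ref{l.support} gives $g_0\in G$, supported in $D(0,r)$, such that the signed measure
$$
\sigma(E)=\mu(g_0(E))-\mu(E)
$$
is not zero. This measure is carried by $D(0,r)$, has no atom and has total mass zero.

The diagonal is null for $|\sigma|\otimes|\sigma|$. By Fubini's theorem, so is the set $\{(x,y):\theta\cdot x=\theta\cdot y\}$ for almost every unit vector $\theta$. For such $\theta$, every hyperplane orthogonal to $\theta$ is $|\sigma|$-null. The Fourier transform of $\sigma$ is continuous and not identically zero, so we may also require that the projection of $\sigma$ on $\bbR\theta$ is not zero. The function $s\mapsto\sigma(\{\theta\cdot x\geq s\})$ is then continuous, vanishes for $|s|\geq r$, and is not identically zero. Opposite half-spaces give opposite values. Therefore every small $t$ equals $\sigma(P)$ for some closed half-space $P$ whose boundary is $|\sigma|$-null and lies at distance at most $r$ from $0$.

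Let $u\in H_\mu$ be supported in $D(0,4r)$ and coincide on $D(0,r)$ with an isometry sending $P$ to $\{x_1\geq0\}$. The element $g=ug_0u^{-1}$ satisfies $\mu(g(E))-\mu(E)=\sigma(u^{-1}(E))$ for $E\subset W$. This number is $t$ for $E=W^+$ and $0$ for $E=\Sigma$.
\end{proof}

\section{Proof of Theorem~\ref{theo.measure}}\label{s.measure}

Let $Q$ be a closed cube in a Lebesgue chart, let $\cK$ be the group of homeomorphisms of $M$ that are the identity outside $Q$, and let $G_Q=G\cap\cK$. By fragmentation, and since $G$ is closed, it suffices to prove that $G_Q$ is dense in $\cK$.

Cut $Q$ into boxes $C_1,\dots,C_N$ by finitely many hyperplanes parallel to its faces, and let $S=\bigcup\partial C_i$. Let $V\subset\cK$ be the group of elements that preserve each $C_i$, and let $\cK_S$ be the set of $h\in\cK$ with $\mu(h(S))=0$. For $h\in\cK_S$ the vector
$$
m(h)=\big(\mu(h(C_1)),\dots,\mu(h(C_N))\big)
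$$
lies in the open simplex $\Pi$ of positive vectors with sum $\mu(Q)$. The map $m:\cK_S\to\Pi$ is onto, by the Oxtoby--Ulam theorem applied to measures with constant density on each box. We claim that
\begin{equation}\label{e.coset}
\cK_S\subset G_QV.
\end{equation}

Assume that $m(h)=m(h')$. The Oxtoby--Ulam theorem, applied in each box, gives $v\in V$ such that $\mu(hv(E))=\mu(h'(E))$ for every Borel set $E$. Then $h'(hv)^{-1}$ belongs to $H_\mu\cap\cK$, and so $h'\in G_QhV$. It follows that the sets $m(\cK_S\cap G_QhV)$, for $h\in\cK_S$, form a partition of $\Pi$ in which distinct double cosets give distinct parts.

Let us check that the parts are open. Fix $h\in\cK_S$ and a spanning tree of the adjacency graph of the boxes. For each edge $\{i,j\}$ of the tree, take a small cube centered at the center of the face $C_i\cap C_j$. We choose these cubes pairwise disjoint and, by avoiding countably many sizes, such that the images of their boundaries under $h$ are $\mu$-null. Apply Lemma~\ref{l.transfer} to their images under $h$, with arbitrary small numbers $t_{ij}$, and let $g\in G_Q$ be the product of the resulting maps. Then $gh\in\cK_S$ and
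$$
m(gh)=m(h)+\sum t_{ij}(e_i-e_j),
$$
where $(e_i)$ is the standard basis of $\bbR^N$. These vectors fill a neighborhood of $m(h)$ in $\Pi$. Since $\Pi$ is connected, there is only one part, which proves~\eqref{e.coset}.

Now let $h$ be any element of $\cK$. Among the slices of $Q$ parallel to a given face, only countably many have an image of positive measure under $h$. Thus $h\in\cK_S$ for arbitrarily fine subdivisions. By~\eqref{e.coset}, some $g\in G_Q$ satisfies $g(C_i)=h(C_i)$ for all $i$. The uniform distance from $g$ to $h$ is at most the largest diameter of the sets $h(C_i)$, which is arbitrarily small. Hence $G$ contains $\homeo_0(M)$.

For the last assertion of the theorem, note that $h\mapsto h_*\mu$ is continuous for the vague topology. So the elements of $\homeo_0(M)$ that rescale $\mu$ form a closed subgroup, which is clearly proper. By what we have proved, any larger subgroup is dense in $\homeo_0(M)$. \qed

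\section{Thickening}\label{s.thick}

In this section and the next one, $(M,L)$ is a classical pair. We show here how to conjugate $L$ by a small homeomorphism so that the graph of each element either degenerates or nearly fills a neighborhood of its former position.

\paragraph{Graphs}
Let $d$ be the usual Riemannian distance on $M$. We also write $d$ for the maximum distance on $M\times M$ and for the uniform distance between maps. If $X$ is a subset of $M$ or of $M\times M$, then $X^r$ denotes its open $r$-neighborhood. Both spaces are geodesic, so $(X^r)^s=X^{r+s}$. The graph of $g$ is denoted by $\Gamma(g)$, and $\Delta=\Gamma(\id)$ is the diagonal. Note that
$$
\Gamma(\phi g\phi^{-1})=\{(\phi(x),\phi(g(x))):x\in M\}.
$$

A compact set $\Lambda\subset M\times M$ is \emph{collapsing} if there is a point $p$ with the following property: for every $x\in M$, there exist a compact connected set $C$ containing $p$ and $x$, and a point $q$, such that $C\times\{q\}\subset\Lambda$. This notion is invariant under $\phi\times\phi$ for every homeomorphism $\phi$.

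\begin{lemm}\label{l.classical}
The fixed point set of every element of $L\setminus\{\id\}$ is nowhere dense. Every sequence tending to infinity in $L$ has a subsequence whose graphs converge, for the Hausdorff distance, to a collapsing set.
\end{lemm}

\begin{proof}
The first assertion follows from analyticity. Let $a_j\to\infty$, and assume that $\Gamma(a_j)\to\Lambda$. In the M\"obius case, a subsequence converges to a constant $q$ outside one point, so $\Lambda\supset M\times\{q\}$.

In the other cases, represent $a_j$ by a matrix of determinant one and divide it by its norm. A subsequence converges to a non-zero singular matrix $T$. Let $w\neq0$ be in its kernel, and let $p=[w]$. If $x=[v]$ with $Tv\neq0$, then $a_j([v+tw])\to[Tv]$ for all $t\geq0$. So we may take $q=[Tv]$, and for $C$ the closure of $\{[v+tw]:t\geq0\}$. Such points $x$ are dense, and the other points are handled by taking Hausdorff limits of the sets $C\times\{q\}$.
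\end{proof}

\paragraph{Moving finite sets}
We use a standard fact of $C^0$ perturbation theory (compare \cite{NiSh75}). \emph{Let $(p_i)$ and $(p_i')$ be two finite families, each made of distinct points, with $d(p_i,p_i')<\rho$. Then some $\psi\in\homeo_0(M)$ with $d(\psi,\id)<\rho$ sends each $p_i$ to $p_i'$.} To see this, join $p_i$ to $p_i'$ by a smooth path $c_i:[0,1]\to M$ of speed less than $\rho$. The diagonal has codimension $n\geq2$, so after a small perturbation we have $c_i(t)\neq c_j(t)$ for all $t$ and all $i\neq j$. A partition of unity extends the velocities to a time-dependent vector field of norm less than $\rho$, and $\psi$ is its time-one map. This is the step that fails on the circle.

\bigskip

We will have to treat a whole compact family of maps by prescribing only finitely many displacements. The next lemma makes this possible.

\begin{lemm}\label{l.color}
Let $\cC\subset\homeo(M)$ be a compact set whose elements have nowhere dense fixed point sets. Let $Y$ be a finite set of colors, and let $\sigma>0$. There are finitely many disjoint closed balls of radii less than $\sigma$, some of them reduced to points, each colored by an element of $Y$, with the following property. For all $g\in\cC$, $x\in M$ and $y,z\in Y$, there is a point $u$ such that
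$$
d(u,x)<\sigma,\qquad d(g(u),g(x))<\sigma,
$$
the point $u$ has color $y$, and the point $g(u)$ has color $z$.
\end{lemm}

\begin{proof}
The families $\cC$ and $\cC^{-1}$ are equicontinuous. In particular, after decreasing $\sigma$, we may ignore the second inequality.

For each $(g,x)\in\cC\times M$ there is a closed ball $D\subset D(x,\sigma/2)$, of positive radius, with $g(D)\cap D=\emptyset$. These conditions are open in $(g,x)$, so $D$ may always be taken from a fixed finite family $\cD$. For each $\tau=(D,y)\in\cD\times Y$ we choose a pair $P_\tau=\{p_\tau,p_\tau'\}\subset D$, as follows, and we give it the color $y$. First take distinct points $p_\tau\in\inte D$, and a number $c>0$ smaller than a third of their mutual distances. Then choose the points $p_\tau'\neq p_\tau$ one after the other, so close to $p_\tau$ that the compact sets
$$
I_\tau=\{d(g(p_\tau),g(p_\tau')):g\in\cC\cup\{\id\}\}
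$$
are pairwise disjoint subsets of $(0,c)$. Let $P=\bigcup P_\tau$. Points of different pairs are more than $c$ apart.

Suppose that $g\in\cC$ and $g(P_\tau)\subset P$. The two points of $g(P_\tau)$ are less than $c$ apart, so they form a pair $P_{\tau'}$. Their distance belongs to $I_\tau\cap I_{\tau'}$, so $\tau'=\tau$. This cannot happen if $\tau=(D,y)$ and $g(D)\cap D=\emptyset$. Thus for every $(g,x,y)$ there is $p\in P$ of color $y$ with $d(p,x)<\sigma/2$ and $g(p)\notin P$. By compactness of $\cC\times M$, there is $r>0$ such that $p$ can always be chosen with
\begin{equation}\label{e.far}
d(p,x)<\sigma/2\quad\text{and}\quad d(g(p),P)>2r.
\end{equation}
We take $r<\sigma/2$ small enough for the closed balls of radius $r$ centered on $P$ to be disjoint, and we give each of them the color of its center.

Choose $s\in(0,r)$ such that $g(D(p,r))\supset D(g(p),s)$ for all $g\in\cC$ and all $p$. Take pairwise disjoint finite sets $Q_z$, $z\in Y$, each meeting every open ball of radius $s$. We give the color $z$ to those points of $Q_z$ that lie outside the balls already colored.

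Given $(g,x,y,z)$, take $p$ of color $y$ satisfying~\eqref{e.far}, and $q\in Q_z\cap D(g(p),s)$. Then $d(q,P)>r$, so $q$ has color $z$. The point $u=g^{-1}(q)$ lies in $D(p,r)$, so it has color $y$ and $d(u,x)<\sigma$.
\end{proof}

\begin{lemm}\label{l.compact}
Let $\cC$ be as in Lemma~\ref{l.color}, and let $\rho,\kappa>0$. There exists $\psi\in\homeo_0(M)$ such that $d(\psi,\id)<3\rho$ and
$$
\Gamma(g)^\rho\subset\Gamma(\psi g\psi^{-1})^\kappa\quad\text{for every }g\in\cC.
$$
\end{lemm}

\begin{proof}
We may assume that $\kappa\leq\rho$. Apply Lemma~\ref{l.color} with a finite set $Y\subset M$ such that $Y^{\kappa/2}=M$, and with $\sigma$ smaller than $\rho/10$ and than the injectivity radius. Call a colored ball \emph{relevant} if its center $c$ and its color $y$ satisfy $d(c,y)<2\rho$.

By moving the centers, we find $\psi'\in\homeo_0(M)$ with $d(\psi',\id)<2\rho$ that sends the center of each relevant ball of color $y$ into $D(y,\kappa/2)$. Let $\psi''$ contract each relevant ball radially towards its center, with support in slightly larger disjoint balls, so that $d(\psi'',\id)<\sigma$. If the contraction is strong enough, $\psi=\psi'\psi''$ sends each relevant ball of color $y$ entirely into $D(y,\kappa/2)$. Moreover $d(\psi,\id)<3\rho$.

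Let $g\in\cC$, and let $(y_0,z_0)$ be at distance less than $\rho$ from a point $(x,g(x))$. Choose $y,z\in Y$ at distance less than $\kappa/2$ from $y_0,z_0$ respectively, and let $u$ be given by Lemma~\ref{l.color}. Since $2\sigma+\rho+\kappa/2<2\rho$, the balls containing $u$ and $g(u)$ are relevant. So the point $(\psi(u),\psi(g(u)))$ of $\Gamma(\psi g\psi^{-1})$ is at distance less than $\kappa$ from $(y_0,z_0)$.
\end{proof}

The set $L\setminus\{\id\}$ is not compact. To control all of it, we split the perturbation into many small steps. Let us call a subset of $M\times M$ \emph{degenerate} if it is equal to $\Delta$ or is collapsing.

\begin{coro}\label{c.thick}
For all $\delta,\eta>0$ there exists $\phi\in\homeo_0(M)$ with $d(\phi,\id)<3\delta$ such that, for every $a\in L$, the set $\Gamma(\phi a\phi^{-1})^\eta$ contains either $\Gamma(a)^\delta$ or a degenerate set.
\end{coro}

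\begin{proof}
Choose an integer $m$ with $\rho:=\delta/m<\eta/9$, and let $\kappa=\eta/(3m)$. We construct $\phi_0=\id,\phi_1,\dots,\phi_m$. Given $\phi_{j-1}$, there is a compact set $K_j\subset L\setminus\{\id\}$ such that
\begin{equation}\label{e.degenerate}
\Gamma(\phi_{j-1}a\phi_{j-1}^{-1})^{\eta/3}\ \text{ contains a degenerate set for every }a\in L\setminus K_j.
\end{equation}
Indeed, a sequence leaving every compact subset of $L\setminus\{\id\}$ has a subsequence tending to $\id$ or to infinity. By Lemma~\ref{l.classical}, the corresponding graphs then accumulate on a degenerate set. Let $\psi_j$ be given by Lemma~\ref{l.compact} for $\cC=\phi_{j-1}K_j\phi_{j-1}^{-1}$, and let $\phi_j=\psi_j\phi_{j-1}$. The map $\phi=\phi_m$ satisfies $d(\phi,\id)<3m\rho=3\delta$.

Fix $a\in L$, and write $\Gamma_j=\Gamma(\phi_ja\phi_j^{-1})$. We have $\Gamma_{j-1}^\rho\subset\Gamma_j^\kappa$ whenever $a\in K_j$. Suppose first that $a$ belongs to every $K_j$. Then $\Gamma_0^{j\rho}\subset\Gamma_j^{j\kappa}$ for $j=1$, and by induction for all $j\leq m$, since
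$$
\Gamma_0^{j\rho}\subset\big(\Gamma_{j-1}^{(j-1)\kappa}\big)^\rho=\big(\Gamma_{j-1}^\rho\big)^{(j-1)\kappa}\subset\Gamma_j^{j\kappa}.
$$
For $j=m$ we get $\Gamma(a)^\delta\subset\Gamma_m^\eta$.

Otherwise, let $j$ be the largest index with $a\notin K_j$. By~\eqref{e.degenerate}, the set $\Gamma_{j-1}^{\eta/3}$ contains a degenerate set. We have $\Gamma_{j-1}\subset\Gamma_j^{\eta/3}$ because $d(\psi_j,\id)<\eta/3$. For $i>j$ we have $\Gamma_{i-1}\subset\Gamma_i^\kappa$ because $a\in K_i$. So $\Gamma_m^\eta$ contains the same degenerate set.
\end{proof}

\section{Proof of Theorem~\ref{theo.exotic}}\label{s.exotic}

We first describe an open set of homeomorphisms that our group will avoid.

\paragraph{Trapping}
Let $k\geq2$. A \emph{$k$-pair} is a pair $(A,B)$ of disjoint subsets of $M$ such that $B$ meets at least $k$ connected components of $M\setminus A$. Both sets are then non-empty. A $k$-pair remains a $k$-pair if we apply a homeomorphism, or if we enlarge the two sets while keeping them disjoint.

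A homeomorphism $g$ is \emph{$k$-trapping} if there is a $k$-pair of compact sets such that $g(A)\subset\inte A$ and $g(B)\subset\inte B$. This property is open and invariant under conjugacy. For every $k$, the group $\homeo_0(M)$ has $k$-trapping elements: in each of $k$ disjoint balls, take a radial map with an attracting center surrounded by an attracting sphere.

\paragraph{Cycles}
To make this notion quantitative, we use the relation between trapping regions and pseudo-orbits that is familiar from Conley's theory (\cite{Conley78}). Let $S$ be a set of homeomorphisms and let $r>0$. A \emph{$(k,r)$-cycle in $S$} is a periodic sequence $(s_i,A_i,B_i)_{i\in\bbZ/\ell\bbZ}$, with $\ell\geq1$, where each \emph{letter} $s_i$ belongs to $S$, each $(A_i,B_i)$ is a $k$-pair, and
$$
\big(s_i(A_{i-1}^r)\big)^r\subset A_i,\qquad\big(s_i(B_{i-1}^r)\big)^r\subset B_i.
$$
These inclusions say exactly that the relation $\Gamma(s_i)^r$ sends $A_{i-1}$ into $A_i$ and $B_{i-1}$ into $B_i$. A $(k,r)$-cycle is also a $(k,r')$-cycle for every $r'<r$.

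\begin{lemm}\label{l.cycles}
\begin{enumerate}
\item For every $r>0$ there exists $k$ such that there is no $(k,r)$-cycle in $\homeo(M)$.
\item Let $S=S^{-1}$. The group generated by $S$ has a $k$-trapping element if and only if there is a $(k,r)$-cycle in $S$ for some $r>0$.
\item If $s$ is a letter of a $(k,r)$-cycle, then $\Gamma(s)^r$ contains no collapsing set.
\item No element of $L$ is $k$-trapping.
\end{enumerate}
\end{lemm}

\begin{proof}
1. Given a cycle, choose $k$ points of $s_1(B_0)$ in distinct components of $M\setminus s_1(A_0)$. The open balls of radius $r$ around them are connected and contained in $B_1$, which is disjoint from $s_1(A_0)\subset A_1$. So these balls are pairwise disjoint, which bounds $k$ in terms of $r$.

2. Given a cycle, the product $s_\ell\cdots s_1$ sends $\overline{A_0}$ into $\inte A_0$ and $\overline{B_0}$ into $\inte B_0$. The two closures are therefore disjoint, and the product is $k$-trapping. Conversely, let $s_\ell\cdots s_1$ be $k$-trapping, with compact pair $(A_0,B_0)$. For $0<i<\ell$, let $A_i=(s_i(A_{i-1}^r))^r$ and $B_i=(s_i(B_{i-1}^r))^r$. For small $r$ the inclusions required at $i=\ell$ hold, by uniform continuity. The sets $A_i$ and $B_i$ are disjoint, since $s_\ell\cdots s_{i+1}$ sends them into $A_0$ and $B_0$. They contain the images of $A_0$ and $B_0$ under $s_i\cdots s_1$, so they form a $k$-pair.

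3. Suppose that $\Gamma(s_i)^r$ contains a collapsing set, with distinguished point $p$. Let $x\in B_{i-1}$, and take $C$ and $q$ as in the definition. Then $q\in B_i$, so $q\notin A_i$, and therefore $C$ is disjoint from $A_{i-1}$. Thus all of $B_{i-1}$ lies in the component of $p$ in $M\setminus A_{i-1}$, which contradicts $k\geq2$.

4. Suppose that $a\in L$ is $k$-trapping, with compact pair $(A,B)$. For small $r$, the triple $(a,A,B)$ is a $(k,r)$-cycle of period one. So is $(a^j,A,B)$ for every $j\geq1$, because $a^j(A^r)\subset a(A^r)$ and $a^j(B^r)\subset a(B^r)$. By item~3 and Lemma~\ref{l.classical}, the positive powers of $a$ stay in a compact subset of $L$. Hence $d(a^j,\id)<r$ for some $j\geq1$, and then $A^r\subset(a^j(A^r))^r\subset A$. This is impossible, since $M$ is connected and $A$ is neither empty nor equal to $M$.
\end{proof}

The next lemma is the inductive step of the construction. Its essential feature is that the size of the perturbation does not depend on $\alpha$.

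\begin{lemm}\label{l.step}
Let $H$ be a conjugate of $L$ in $\homeo(M)$, and assume that there is no $(k,\delta)$-cycle in $L\cup H$. For every $\alpha>0$ there exists $\phi\in\homeo_0(M)$, with $d(\phi,\id)<6\delta$, such that there is no $(k,\alpha)$-cycle in $\phi L\phi^{-1}\cup H$.
\end{lemm}

\begin{proof}
Let $\phi$ be given by Corollary~\ref{c.thick} for the parameters $2\delta$ and $\alpha/2$, and suppose that there is a $(k,\alpha)$-cycle in $\phi L\phi^{-1}\cup H$. Consider a letter $s=\phi a\phi^{-1}$ that is not in $H$. By item~3 of Lemma~\ref{l.cycles}, the set $\Gamma(s)^{\alpha/2}$ contains either $\Gamma(a)^{2\delta}$ or $\Delta$. In the first case we call the letter \emph{thick}. If it is not thick, then $\Delta^{\alpha/2}\subset\Gamma(s)^\alpha$, and we replace $s$ by $\id\in H$. We obtain a $(k,\alpha/2)$-cycle whose letters are thick or belong to $H$. By items~2 and~4 of Lemma~\ref{l.cycles}, at least one letter is thick.

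List the thick letters cyclically as $\phi a_j\phi^{-1}$. Let $X_j$ and $Y_j$ be the $k$-pairs just before and just after the $j$-th one. Let $h_j\in H$ be the product, possibly empty, of the letters between this thick letter and the next. Taking images, neighborhoods and inclusions of pairs componentwise, we have
$$
\big(a_j(X_j^{2\delta})\big)^{2\delta}\subset Y_j,\qquad h_j(Y_j)\subset X_{j+1}.
$$
Set $U_j=X_j^\delta$ and $V_j=(a_j(X_j^{2\delta}))^\delta$. The inclusions $a_j(X_j)\subset a_j(U_j)\subset V_j\subset Y_j$ show that $U_j$ and $V_j$ are $k$-pairs. Furthermore
$$
\big(a_j(U_j^\delta)\big)^\delta=V_j,\qquad\big(h_j(V_j^\delta)\big)^\delta\subset\big(h_j(Y_j)\big)^\delta\subset U_{j+1}.
$$
This is a $(k,\delta)$-cycle in $L\cup H$, a contradiction.
\end{proof}

We now perturb the two copies of $L$ in turn. The alternation is what makes the limit a homeomorphism.

\begin{coro}\label{c.dense}
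Every $f_0\in\homeo_0(M)$ is a uniform limit of homeomorphisms $f$ such that, for some $k$ depending on $f$, the group $\langle L,fLf^{-1}\rangle$ has no $k$-trapping element.
\end{coro}

\begin{proof}
Let $\varepsilon>0$ and $\delta_0=\varepsilon/6$. By item~1 of Lemma~\ref{l.cycles}, we may fix $k$ such that there is no $(k,\delta_0)$-cycle at all. We construct homeomorphisms $f_j$ and positive numbers $\delta_j\leq2^{-j}\delta_0$ such that
\begin{equation}\label{e.induction}
\text{there is no $(k,\delta_j)$-cycle in }L\cup f_jLf_j^{-1}.
\end{equation}
Given $f_j$ and $\delta_j$, choose first $\delta_{j+1}\leq\delta_j/2$, and then $\alpha>0$, such that
\begin{align*}
d(x,y)\leq6\delta_{j+1}&\ \Longrightarrow\ d(f_j(x),f_j(y))\leq2^{-j}\varepsilon,\\
d(x,y)<\alpha&\ \Longrightarrow\ d(f_j^{-1}(x),f_j^{-1}(y))<\delta_{j+1}.
\end{align*}
Lemma~\ref{l.step} gives $\phi_j$, with $d(\phi_j,\id)<6\delta_j$, such that there is no $(k,\alpha)$-cycle in $\phi_jL\phi_j^{-1}\cup f_jLf_j^{-1}$. We set
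$$
f_{j+1}=f_j^{-1}\phi_j.
$$
By the choice of $\alpha$, we have $(f_j(X))^\alpha\subset f_j(X^{\delta_{j+1}})$ for every $X\subset M$. So conjugation by $f_j$ would turn a $(k,\delta_{j+1})$-cycle in $L\cup f_{j+1}Lf_{j+1}^{-1}$ into a $(k,\alpha)$-cycle in $f_jLf_j^{-1}\cup\phi_jL\phi_j^{-1}$. This proves~\eqref{e.induction} for $j+1$.

We have $f_{j+2}=\phi_j^{-1}f_j\phi_{j+1}$, and hence
$$
d(f_{j+2},f_j)\leq d(\phi_j^{-1},\id)+d(f_j\phi_{j+1},f_j)\leq2^{1-j}\varepsilon.
$$
The sequences $(f_{2j})$ and $(f_{2j+1})$ therefore converge uniformly to continuous maps $f$ and $f'$, and $d(f,f_0)<3\varepsilon$. Since $f_jf_{j+1}=\phi_j$ tends to the identity, we get $ff'=f'f=\id$. Thus $f$ is a homeomorphism.

Suppose that $\langle L,fLf^{-1}\rangle$ has a $k$-trapping element. Then there is a $(k,r)$-cycle in $L\cup fLf^{-1}$ for some $r>0$. Choose an even $j$ such that $d(f_j,f)<r/2$ and $\delta_j<r/2$. For every $a\in L$ we have $\Gamma(f_jaf_j^{-1})^{r/2}\subset\Gamma(faf^{-1})^r$. Replacing $f$ by $f_j$ in the letters thus gives a $(k,r/2)$-cycle in $L\cup f_jLf_j^{-1}$, which contradicts~\eqref{e.induction}.
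\end{proof}

It remains to choose the starting point $f_0$.

\begin{lemm}\label{l.start}
Every finite subset of $\homeo_0(M)$ is contained in $\langle L,f_0Lf_0^{-1}\rangle$ for some $f_0\in\homeo_0(M)$.
\end{lemm}

\begin{proof}
In each classical pair, an open subset of $M$ is identified with $\bbR^n$ in such a way that translations and positive homotheties are restrictions of elements of $L$. It is the complement of a point, an open hemisphere or an affine chart, respectively. Since $L$ is transitive, fragmentation shows that $\homeo_0(M)$ is generated by the $L$-conjugates of the homeomorphisms with compact support in $\bbR^n$. Each such homeomorphism is a commutator of two others, by Anderson's trick (\cite{Anderson58}). So it suffices, given $v_1,\dots,v_N$ supported in a ball $D(0,R)$, to find $f_0$ such that $\langle L,f_0Lf_0^{-1}\rangle$ contains all the commutators $[v_i,v_j]$.

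Take $x_1,\dots,x_N\in\bbR^n$ linearly independent over $\mathbb{Q}$, and let $Z=\{x_1,\dots,x_N,3x_1,\dots,3x_N\}$. For $i\neq j$ we have $(Z-x_i)\cap(Z-x_j)=\{0\}$. After multiplying all the $x_i$ by a large constant, distinct points of $\bigcup_i(Z-x_i)$ are more than $6R$ apart. Let $T_i$ be the translation by $x_i$, let $a(x)=3x$, and define
$$
f_0=\prod_iT_iv_iT_i^{-1},\qquad w_i=T_i^{-1}(f_0af_0^{-1})a^{-1}T_i.
$$
The map $w_i$ belongs to $\langle L,f_0Lf_0^{-1}\rangle$. It is supported in the balls of radius $3R$ centered on $Z-x_i$, and it coincides with $v_i$ on $D(0,3R)$. For $i\neq j$, the supports of $w_i$ and $w_j$ can meet only in this last ball. Hence $[w_i,w_j]=[v_i,v_j]$.
\end{proof}

We can now prove the theorem. Choose $h_i\in\mathcal U_i$, and use Lemma~\ref{l.start} to write the $h_i$ as words in $L$ and $f_0Lf_0^{-1}$. If $f$ is close enough to $f_0$, these words still belong to the sets $\mathcal U_i$ when $f_0$ is replaced by $f$. Take such an $f$ from Corollary~\ref{c.dense}, with its integer $k$, and let $G$ be the closure of $\langle L,fLf^{-1}\rangle$ in $\homeo_0(M)$. This group contains $L$ and meets every $\mathcal U_i$. It is connected because $L$ is. It has no $k$-trapping element, since trapping is an open property, and so it is proper.

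Finally, let $k(G)$ be the least integer $k\geq2$ such that $G$ has no $k$-trapping element. This is a conjugacy invariant, and it is finite for the groups just constructed. If $\mathcal U_1$ is the set of $\ell$-trapping elements of $\homeo_0(M)$, then $k(G)>\ell$. So the invariant takes infinitely many values. \qed

\section{Proof of Theorem~\ref{theo.regular}}\label{s.regular}

Let $G$ be the closed group generated by $g$ and $PSL(2,\bbC)$, and identify $\bbS^2$ with $\bbC\cup\{\infty\}$. We start by zooming in at the point of differentiability, a classical device (compare \cite{KwTa13,LaTa23}). After composing with M\"obius maps, we may assume that $g$ fixes $0$ and $\infty$, and that its derivative $A$ at $0$ is invertible and not conformal. The maps $g_j(z)=j\,g(z/j)$ belong to $G$ and converge to $A$ uniformly on compact subsets of $\bbC$. There is $c>0$ with $|g(z)|\geq c\min(|z|,1)$, so that $|g_j(z)|\geq c\min(|z|,j)$. The convergence is therefore uniform on the sphere, and $A\in G$.

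Let $\mathfrak g$ be the set of Lipschitz vector fields on $\bbS^2$ whose flow lies in $G$. It is invariant under M\"obius maps. It is a real vector space, by the Lie--Trotter product formula. By Gronwall's inequality, it contains every Lipschitz field that is a uniform limit of its elements. We write vector fields on $\bbC$ as complex functions. Real linear fields extend to Lipschitz fields on the sphere, since in the chart $1/z$ they are homogeneous of degree one and smooth away from the origin.

The flow $Ae^{it}A^{-1}$ lies in $G$. Its generator has the form $\alpha z+\beta\bar z$, and $\beta\neq0$ because $A$ preserves orientation and is not conformal. As $\alpha z\in\mathfrak g$, we get $\beta\bar z\in\mathfrak g$. Conjugating by rotations and taking real multiples gives $\lambda\bar z\in\mathfrak g$ for every $\lambda\in\bbC$. Conjugating by $z\mapsto1/z$, and then by translations, we find that $\mathfrak g$ contains all the fields
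$$
z\mapsto\lambda E(z-\zeta)\qquad(\lambda,\zeta\in\bbC),\qquad\text{where }E(z)=z^2/\bar z.
$$

In the sense of distributions, $\partial_z^2E=2/\bar z$, and so $\partial_z^3E$ is $2\pi$ times the Dirac mass at $0$. Hence every smooth compactly supported function $u:\bbC\to\bbC$ satisfies
$$
u(z)=\frac1{2\pi}\int_\bbC(\partial_z^3u)(\zeta)\,E(z-\zeta)\,d\mathrm{Leb}(\zeta).
$$
The integrand, seen as a vector field on the sphere, depends continuously on $\zeta$ in the uniform norm, and it vanishes for large $\zeta$. The Riemann sums thus converge uniformly, and $u\in\mathfrak g$. Using two charts and a partition of unity, we see that $\mathfrak g$ contains every smooth vector field. The flows of these fields generate a dense subgroup of $\homeo_0(\bbS^2)$, because in dimension two every element of this group is a uniform limit of diffeomorphisms smoothly isotopic to the identity. So $G=\homeo_0(\bbS^2)$.

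For the last assertion, recall that a quasiconformal homeomorphism of the sphere has an invertible derivative almost everywhere, and that it is a M\"obius map if this derivative is almost everywhere conformal (\cite{Ahlfors66}). \qed

\begin{coro}
Let $G$ be a closed group with $PSL(2,\bbC)\subsetneq G\subsetneq\homeo_0(\bbS^2)$. Then $G$ is not a Lie group, and it is not conjugate to a subgroup of either group of Question~\ref{q.list}.
\end{coro}

\begin{proof}
Suppose that $G$ is a Lie group. As a homogeneous space of $G$, the sphere then has a $G$-invariant smooth structure. The closed subgroup $PSL(2,\bbC)$ acts smoothly and transitively, so this structure is the usual one. Thus $G$ contains a non-conformal diffeomorphism, which contradicts Theorem~\ref{theo.regular}. The second assertion holds because $PSL(2,\bbC)$ preserves no probability measure and, being $2$-transitive, commutes with no fixed point free involution.
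\end{proof}

\end{document}
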